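\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\newcommand{\kk}{\mathsf{k}}
\newcommand{\bkk}{\bar{\mathsf{k}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\type}[1]{$\mathsf{X}_{(#1)}$}
\newcommand{\gw}[1]{\langle #1\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cl}{cl}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

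\title[Fano threefolds over arbitrary fields]{Fano threefolds with higher geometric Picard rank: rationality over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We decide rationality and unirationality, over an arbitrary field, for all six types of geometrically rational Fano threefolds whose Picard number is~$1$ and whose geometric Picard number is larger. In particular, such a divisor of multidegree $(1,1,1,1)$ in a form of $(\PP^1)^4$ is never rational, even over a finite field. The obstruction is the parity of the number of rational curves through two points.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The results}

This paper is about rationality of the threefolds in Table~\ref{table} over a field~$\kk$ of any characteristic. A threefold of one of these types is a smooth projective $\kk$-variety~$X$ such that $X_{\bkk}$ is as in the table. In characteristic~$0$ every geometrically rational Fano threefold with $\rho(X)=1<\rho(X_{\bkk})$ has one of the six types, see \cite[Theorem~1.1]{KP}.

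\begin{table}[h]
\begin{tabular}{lcp{0.66\textwidth}}
\hline
 & $\rho(X_{\bkk})$ & $X_{\bkk}$\\
\hline
\type{3,3} & 2 & complete intersection of three $(1,1)$-divisors in $(\PP^3)^2$\\
\type{1,1,1,1} & 4 & $(1,1,1,1)$-divisor in $(\PP^1)^4$\\
\type{4,4} & 2 & smooth quadric blown up in a rational normal quartic\\
\type{2,2,2} & 3 & complete intersection in $(\PP^2)^3$ of divisors of degrees $(1,1,0)$, $(1,0,1)$, $(0,1,1)$\\
\type{2,2} & 2 & $(1,1)$-divisor in $(\PP^2)^2$\\
\type{1,1,1} & 3 & $(\PP^1)^3$\\
\hline
\end{tabular}
\caption{The six types}\label{table}
\end{table}

Our main result is the following.

\begin{theorem}\label{main}
Let $\kk$ be any field and let $X$ be a threefold from Table~\textup{\ref{table}} with $\rho(X)=1$.
\begin{enumerate}
\item[(i)] $X$ is $\kk$-unirational exactly when it has a $\kk$-point.
\item[(ii)] For the types \type{4,4}, \type{2,2,2}, \type{2,2} and \type{1,1,1}, the same condition is equivalent to $\kk$-rationality.
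\item[(iii)] For the types \type{3,3} and \type{1,1,1,1}, the variety $X$ is not $\kk$-rational.
\end{enumerate}
\end{theorem}

In characteristic~$0$, Kuznetsov and Prokhorov \cite[Theorem~1.2]{KP} proved all of this except the non-rationality of type \type{1,1,1,1}, which is their Conjecture~1.3. That case was settled in characteristic~$0$ by Katzarkov, Kontsevich, Pantev and Yu~\cite{KKPY} with their theory of atoms. Their argument depends on weak factorization and on Iritani's blowup theorem~\cite{Ir}, both of which are theorems in characteristic~$0$. The intermediate Jacobian method of Benoist and Wittenberg~\cite{BW} does work in positive characteristic. However, for type \type{1,1,1,1} the intermediate Jacobian is an elliptic curve, and over a finite field all its torsors are trivial, so neither gives an obstruction.

For the two types in~(iii) we obtain a criterion with no hypothesis on $\rho(X)$. Let $H_i$ be the hyperplane classes of the factors of the ambient product.

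\begin{theorem}\label{criterion}
A threefold of type \type{3,3} or \type{1,1,1,1} over any field~$\kk$ is $\kk$-rational if and only if it has a $\kk$-point and the Galois group fixes one of the classes~$H_i$.
\end{theorem}

The proofs are distributed as follows:
\begin{itemize}
\item rationality is established in Propositions~\ref{three} and~\ref{x44};
\item unirationality is established in Propositions~\ref{uni1111} and~\ref{uni33};
\item Theorem~\ref{criterion}, which contains~(iii), is proved in \S\ref{sec:end}.
\end{itemize}

\subsection{The proofs}

The constructions in \S\ref{sec:constr} start from the projections used in~\cite{KP}. We replace the Minimal Model Program by explicit arguments that hold over every field.

Non-rationality reduces to the case of a finite field. If $X$ is rational, some tower of blowups $Y\to X$ has a birational morphism to~$\PP^3$. As in~\cite{BW}, this needs only principalization in dimension~$3$. Lines in~$\PP^3$ then give a two-point Gromov--Witten invariant of~$Y$ equal to~$1$. On the other hand, there is a real threefold $X_\RR$ of the same type with disconnected real locus. For every tower over $X_\RR$ the corresponding invariants are even (\S\ref{sec:real}).

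The centres of the tower $Y\to X$ need not lift to characteristic~$0$. We therefore approximate their numerical classes $2$-adically by classes of curves over $\RR((t))$. The invariants of a blowup are not continuous in these classes, because a rational centre can be a component of a stable map. In \S\ref{sec:gw} we split each invariant into finitely many pieces which are continuous. In \S\ref{sec:end} we show that every piece is even.

Several of the tools are borrowed. In characteristic~$0$ it is known that the invariants of a blowup are determined by those of the variety and the centre together with topological data \cite{HLR,Ir}. Localization on $\Bl_{B\times0}(Y\times\PP^1)$ appears in \cite{FL,Ir,LY}. Our use of the WDVV equation follows Gathmann's treatment of blowups of points~\cite{Ga}. The smoothing of combs comes from \cite{GHS,Ko}, and transversality for real curves from~\cite{We}.

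\section{Rationality and unirationality constructions}\label{sec:constr}

In this section we prove parts (i) and (ii) of Theorem~\ref{main}. Nishimura's lemma says that a proper variety has a $\kk$-point if it receives a rational map from a smooth variety with a $\kk$-point. So a point is necessary, and we fix $x\in X(\kk)$.

For all types except \type{4,4}, the classes $H_i$ form a basis of $\Pic(X_{\bkk})$ by the Lefschetz theorem. The dual basis is represented by lines contracted by the projections that forget one factor. Hence the $H_i$ generate the nef cone, and the Galois group permutes them. For type \type{4,4} let $H_1$ be the hyperplane class of the quadric and put $H_2=-K_X-H_1$. As $K_X^2H_1=K_X^2H_2$ and $\rho(X)=1$, the Galois group swaps them.

Since $H^1(X,\cO_X)=0$, the Picard scheme is \'etale. Thus $H_1$ is defined over a separable extension $\kk'/\kk$ of degree $\rho(X_{\bkk})$, and it gives an embedding $X\subset\Res_{\kk'/\kk}\PP^n$. If $\kk'/\kk$ is quadratic, a bar denotes conjugation.

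If one of the bilinear equations of $X_{\bkk}$ has left and right kernel vectors that are coordinates of a point of $X_{\bkk}$, that point is singular. It follows that the equations are nondegenerate for types \type{2,2} and \type{2,2,2}, and that every nonzero form in the net defining type \type{3,3} has rank at least~$3$.

\subsection{Rationality}

\begin{lemma}\label{herm}
Suppose $X$ is birational to the zero locus in $\Res_{\kk'/\kk}\PP^2$ of a Hermitian form of rank at least~$2$. Then $X$ is $\kk$-rational.
\end{lemma}

\begin{proof}
Apply Nishimura's lemma to the projection from the kernel. It gives an isotropic vector outside the kernel, so the form can be written as $\Tr(z_0\bar z_1)+cz_2\bar z_2$. For $z_0=1$ the equation is linear in~$z_1$.
\end{proof}

\begin{proposition}\label{three}
If $X$ has type \type{1,1,1}, \type{2,2} or \type{2,2,2}, it is $\kk$-rational.
\end{proposition}

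\begin{proof}
In the first case $X=\Res_{\kk'/\kk}\PP^1$, and in the second Lemma~\ref{herm} applies. In the third we check over~$\bkk$ that the projection $X\dashrightarrow\Res_{\kk'/\kk}\PP^1$ from $x=(v_1,v_2,v_3)$ is birational. Let $G_{ij}$ be the equations, with $G_{ji}$ the transpose of~$G_{ij}$. Write points as $u_i+t_iv_i$ and put $l_{ij}(u_i)=G_{ij}(u_i,v_j)$. These linear forms are nonzero. The equations become
\[
G_{ij}(u_i,u_j)+t_il_{ji}(u_j)+t_jl_{ij}(u_i)=0.
\]
This is a linear system for the $t_i$ with determinant $\pm(l_{12}l_{23}l_{31}+l_{21}l_{32}l_{13})$. If the determinant vanished identically, then $l_{ij}=c_{ij}l_i$ for some forms~$l_i$, with $c_{12}c_{23}c_{31}+c_{21}c_{32}c_{13}=0$. The differentials $l_{ij}+l_{ji}$ of the equations at~$x$ would then be dependent, contrary to smoothness.
\end{proof}

\begin{proposition}\label{x44}
If $X$ has type \type{4,4}, it is $\kk$-rational.
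\end{proposition}

\begin{proof}
Let $\pi_i\colon X_{\kk'}\to Q_i$ be the two conjugate blowups, with centres~$\Gamma_i$. The nontrivial fibres of $\pi_2$ are the strict transforms of the secants of $\Gamma_1$ that lie on~$Q_1$. Tangent lines count as secants.

\emph{Case 1: $\Gamma_1$ has a $\kk'$-point~$p$.} We first find a connected $\kk$-curve $C\subset X$ of bidegree $(1,1)$. Put $L=\pi_1^{-1}(p)$. If $L$ meets $\bar L$, take $C=L\cup\bar L$. Otherwise $p\notin\pi_1(\bar L)$, and exactly one line on $Q_1$ passes through $p$ and meets $\pi_1(\bar L)$. Let $M$ be its strict transform. If the line is not a secant, $M$ is the only irreducible $(1,1)$-curve meeting $L$ and~$\bar L$, and we take $C=M$. If it is a secant, $M$ is a fibre of $\pi_2$ disjoint from~$\bar L$, so a fibre $M'$ of $\pi_1$ meets both $M$ and~$\bar L$. Uniqueness of the line gives $\bar M'=M$, and we take $C=M\cup M'$.

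Projections from the conjugate lines $\pi_i(C)$ define $X\dashrightarrow\Res_{\kk'/\kk}\PP^2$. A general fibre of the first projection is a line on $Q_1$ that meets $\pi_1(C)$ and misses~$\Gamma_1$. On $Q_2$ it becomes a conic meeting $\pi_2(C)$. The general fibres of the second projection are lines, so this conic is not contracted, and it maps isomorphically to a line. Hence $X$ is birational to a geometrically irreducible hypersurface, of bidegree $(1,1)$ by symmetry. Lemma~\ref{herm} applies.

\emph{Case 2: $\Gamma_1(\kk')=\varnothing$.} Then $\kk$ is infinite and $\pi_i(x)\notin\Gamma_i$. A secant through $\pi_1(x)$ would lie on $Q_1$ and force $\pi_2(x)\in\Gamma_2$. So projection from $\pi_1(x)$ maps $\Gamma_1$ to a smooth rational quartic $\Gamma'\subset\PP^3$. Over~$\bkk$ this is a $(1,3)$-curve on a smooth quadric~$S$.

The system of anticanonical divisors with a triple point at~$x$ is defined over~$\kk$. The projection identifies it with the system of cubics through~$\Gamma'$. The exact sequence
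\[
0\to\cO_{\PP^3}(1)\to I_{\Gamma'}(3)\to\cO_S(2,0)\to0
\]
shows that $I_{\Gamma'}(3)$ is globally generated and that the resulting map to $\PP^6$ embeds $\PP^3\setminus S$. A general cubic $T$ through $\Gamma'$ is therefore smooth, and cuts $S$ residually in two disjoint lines $l_1,l_2$. On $T$ the system is $|-K_T+l_1+l_2|$, which maps $T$ onto a quintic del Pezzo surface. A general $\kk$-pencil of hyperplanes thus makes $X$ birational to a quintic del Pezzo surface over $\kk(t)$. Such a surface is rational over any ground field \cite[\S9.4]{Poo}.
\end{proof}

\subsection{Unirationality}

\begin{proposition}\label{uni1111}
If $X$ has type \type{1,1,1,1}, it is $\kk$-unirational.
\end{proposition}

\begin{proof}
Put $x$ at infinity in every factor. On $\Res_{\kk'/\kk}\mathbb A^1$ the equation $G(u)$ is multilinear of degree~$3$. Since $X$ is smooth at~$x$, we can rescale so that its cubic part is $G_3=u_1u_2u_3u_4\sum u_i^{-1}$. The surface
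\[
S=\{p\in\PP^3: G_3(p)=0,\ p_1p_2p_3p_4\ne0\}
\]
is $\kk$-rational by inversion, and $dG_3$ does not vanish on it. For $p\in S$ write
\[
G(u+tp)=G(u)+t\,g_1(u,p)+t^2g_2(u,p).
\]
Here $g_1=\sum p_i\partial_iG(u)$ and $g_2=\sum p_ip_j(u_k+u_l+c_{ij})$, where $\{i,j,k,l\}=\{1,2,3,4\}$. The locus $\{(u,p):g_2=0\}$ is an affine bundle over~$S$, so it is $\kk$-rational. It maps to $X$ by $(u,p)\mapsto u-G(u)p/g_1$.

Let $u\in X$ be general. The curve $\{G_3=g_2(u,\cdot)=0\}\subset\PP^3$ passes through a coordinate point, where $g_1\ne0$, and it contains no coordinate line. Hence it has a point $p\in S$ with $g_1\ne0$. The pair $(u,p)$ maps to~$u$, so the map is dominant.
\end{proof}

\begin{proposition}\label{uni33}
If $X$ has type \type{3,3}, it is $\kk$-unirational.
\end{proposition}

\begin{proof}
The threefold is cut out by three Hermitian forms. Write $x=[v]$ and write vectors as $u+tv$, with $u\in\kk'^3$. The equations become $q(u,\bar u)+\Tr(\bar t\mu(u))=0$ in~$\kk^3$, where $\mu\colon\kk'^3\to\kk'^3$ is linear. Smoothness at $x$ means that $\Tr\circ\mu$ is surjective, so $\mu$ has rank $2$ or~$3$.

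\emph{Rank $2$.} For suitable coordinates $y_1,y_2,y_3$ and a suitable splitting $\kk^3=\kk\oplus\kk'$, the equations are
\[
q_0(y,\bar y)+\Tr(\bar ty_1)=0,\qquad q_1(y,\bar y)+\bar ty_2=0.
\]
The second form has rank at least~$3$, so $q_1$ is not identically zero on $\{y_2=0\}$. Setting $y_2=1$ and eliminating~$t$ makes $X$ birational to a geometrically integral cubic $V\subset\PP^4$. The third point on the line through two conjugate points gives a dominant map $\Res_{\kk'/\kk}(V_{\kk'})\dashrightarrow V$. Its source is $\kk$-rational, because $X_{\kk'}$ projects birationally to~$\PP^3$.

\emph{Rank $3$.} We may take $\mu$ to be the identity. Over $\bkk$ the equations read $q(u,u')+t'u+tu'=0$. The map $(u,u')\colon\Bl_xX\to\PP^2\times\PP^2$ is a morphism, given by the classes $H_i-E$, where $E$ is the exceptional divisor. It is generically finite, since $(H_1-E)^2(H_2-E)=2$. If a divisor $d_1H_1+d_2H_2-mE$ had image of dimension at most~$1$, then $m=d_1+3d_2=3d_1+d_2=3d_1+3d_2$, which is impossible. So only finitely many $u\in\PP^2$ satisfy $q(u,u)\in\bkk u$, as each of them gives a contracted curve. Consequently
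\[
\Sigma=\{(a,u)\in\PP^2\times\PP^2: a\cdot u=a\cdot q(u,u)=0\}
\]
is an irreducible $\kk$-rational surface, and it surjects onto the $a$-plane.

The open set $\{u\ne u'\}$ of $X$ is isomorphic to the same open set in the $\kk$-variety $\{a\cdot u=a\cdot u'=a\cdot q(u,u')=0\}$. This variety is generically a conic bundle over the $a$-plane. The generic conic is smooth, for otherwise its two rulings would make $X_{\bkk}$ reducible. It has a point over $\kk(\Sigma)$, so $X$ is $\kk$-unirational.
\end{proof}

\section{Gromov--Witten invariants of towers of blowups}\label{sec:gw}

In this section we describe how the genus zero invariants of an iterated blowup depend on the classes of its centres. From now on we fix one of the types \type{3,3}, \type{1,1,1,1}, and we put $r=1$ or $r=2$, respectively.

\subsection{Towers and their invariants}

A \emph{base} is a threefold $X$ of the fixed type over a perfect field, such that the Galois group acts on the $H_i$ through an involution without fixed points, and every invariant divisor class is defined over the ground field. A \emph{tower} is a sequence
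\[
Y_n\to\dots\to Y_0=X,\qquad Y_i=\Bl_{B_i}Y_{i-1},
\]
where $X$ is a base and each $B_i$ is a smooth curve, irreducible over the ground field. Let $E_i$ be the exceptional divisor.

A geometric curve on $Y_i$ has a class in $L_i=\Hom(\Pic Y_i,\ZZ)$. The classes of lines identify $L_0$ with~$\ZZ^r$. Further, $L_i=L_{i-1}\oplus\ZZ f_i$, where $f_i$ is the class of a fibre and $E_i$ vanishes on $L_{i-1}$. Write $b\in L_i$ as $b_0+\sum b_jf_j$ with $b_0\in L_0$, and put
\[
\deg b=-K_X\cdot b_0,\qquad \kappa(b)=-K_{Y_i}\cdot b=\deg b+\textstyle\sum_{j\ge1}b_j.
\]
Call $b$ \emph{positive} if $b_0\in\NN^r\setminus\{0\}$, or if $b_0=0$ and the first nonzero $b_j$ is positive. Nonzero effective classes are positive, and so are sums of positive classes.

Suppose $B_i$ has $s_i$ geometric components, each of genus $g_i$ and class $\gamma_i\in L_{i-1}$. The \emph{shape} of the tower consists of all the $s_i$ and $g_i$, and of the numbers $\kappa(\gamma_i)$ for those $i$ with $g_i=0$. Fix a shape, and let $\mathbb A$ be the affine space over $\QQ_2$ of sequences $\gamma=(\gamma_i)$ with these values of~$\kappa$. A \emph{positive point} of $\mathbb A$ is a sequence of positive classes $\gamma_i\in L_{i-1}$.

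Let $A^*(Y_i)$ be the ring of cycles over the ground field modulo numerical equivalence, with coefficients in~$\QQ_2$. Its standard basis consists of~$1$, the dual bases of $\Pic Y_i$ and~$L_i$, and the class $\pt$ of degree~$1$. For $D\in\Pic Y_{i-1}$ we have
\[
D^2E_i=0,\qquad DE_i^2=-s_i\,D\cdot\gamma_i,\qquad E_i^3=-s_i(\kappa(\gamma_i)+2g_i-2).
\]
So the structure constants are polynomial functions on~$\mathbb A$. We fix $D_i\in\Pic Y_i\otimes\QQ_2$ whose coordinates are linearly independent over~$\QQ$ and do not depend on the tower. Then $D_i\cdot\beta\ne0$ for every nonzero $\beta\in L_i$.

The stack $\Mb_{0,k}(Y_i,\beta)$ of stable maps of class $\beta\in L_i$ is proper with finite stabilizers in every characteristic~\cite{AO}. It has a virtual class of dimension $\kappa(\beta)+k$. Compatibility with forgetting points and with gluing, the divisor and WDVV equations, and deformation invariance all hold in positive and mixed characteristic~\cite{Pom}. When a genus zero curve is cut at a node, each side pushes forward to a cycle defined over the ground field. Hence the gluing formula can be written with dual bases of $A^*(Y_i)$.

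For a collection $a$ of basis elements of codimension at least~$2$, put $w(a)=\sum(\operatorname{codim}a_u-1)$. For $\beta\ne0$ we write $\gw a_\beta$ for the primary invariant with these insertions. It vanishes unless $w(a)=\kappa(\beta)$. By deformation invariance over~$\ZZ$, all bases have the same invariants.

Let $p$ be the universal curve and $\varphi$ the universal map. A \emph{tautological integral} is the integral over the virtual class of a polynomial in evaluation classes, $\psi$-classes and classes $\operatorname{ch}_j(Rp_*\varphi^*V)$.

\begin{lemma}\label{reduction}
A tautological integral of class $\beta\ne0$ on $Y_i$ is a linear combination of products $\gw{a_1}_{\beta_1}\cdots\gw{a_t}_{\beta_t}$ with $\sum\beta_u=\beta$. The coefficients are given by formulas that do not depend on the tower or on the field. They are polynomials in the structure constants, the insertions, $\operatorname{ch}V$ and the~$\beta_u$, divided by products of numbers $D_i\cdot\sum_{u\in I}\beta_u$ with $I\ne\varnothing$.
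\end{lemma}

\begin{proof}
Apply Grothendieck--Riemann--Roch to the representable morphism~$p$, as in~\cite{CG}. This replaces one factor $\operatorname{ch}_j$ by $\psi$-classes and evaluation classes at an old marking, at a new marking, or at a node. The other factors are compatible with forgetting and gluing, so we can remove them one at a time.

Next use the divisor equation for $D_i$ to arrange that there are at least three markings, up to terms of smaller degree in~$\psi$. This is the only step that divides by a non-constant number. With three markings a $\psi$-class is a sum of boundary divisors, which lowers the degree in~$\psi$. Finally, insertions of $1$ and of divisors are removed by the usual axioms, and integrals of class zero are explicit.
\end{proof}

The same procedure computes the tautological integrals of a smooth curve.

\subsection{Localization}

We now look at one step of a tower and write $\pi\colon Y'\to Y$ for $Y_i\to Y_{i-1}$. We drop the index from $B_i$, $E_i$, $f_i$, and put $\cN=\cN_{B/Y}$. Consider
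\[
W=\Bl_{B\times0}(Y\times\PP^1)
\]
with the action of $\mathbb G_{\mathrm m}$ on~$\PP^1$, and let $\lambda$ be the equivariant parameter. The fibre over $0$ is $Y'\cup\bE$, where $\bE=\PP_B(\cN\oplus\cO)$. The fixed locus consists of $Y\times\infty$, of~$Y'$, and of a section $B\subset\bE$. The one-dimensional orbits over $0$ are the lines in the fibres of $\bE\to B$ that join $B$ to $E=Y'\cap\bE$.

We regard $\beta\in L_i$ as a class on~$W$. In characteristic~$0$ the localization formula of~\cite{GP} writes an equivariant integral over $\Mb_{0,k}(W,\beta)$ as a sum of two kinds of terms. One term comes from maps to $Y\times\infty$, and occurs only if $E\cdot\beta=0$. The others are indexed by trees, whose vertices are stable maps to $Y'$ or to $B$ and whose edges are covers of the lines above.

\begin{lemma}\label{loc}
This formula holds, with the same terms, in every characteristic.
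\end{lemma}

\begin{proof}
Let $A$ be sufficiently ample on~$Y$. The system $|A\boxtimes\cO(2)-\bE|$ embeds $W$ equivariantly in $P=\PP(V_0\oplus V_1\oplus V_2)$, where $V_j$ has weight~$j$. The fibre over $0$ lies in $\PP(V_0\oplus V_1)$, and $W\cap\PP(V_2)=Y\times\infty$. Let $U\subset\Mb_{0,k}(P)$ be the open substack of maps of the relevant degree that miss $\PP(V_2)$ or miss $\PP(V_0\oplus V_1)$. It contains $\Mb_{0,k}(W,\beta)$, and it has an obvious model that is a smooth quotient stack over~$\ZZ$.

In characteristic~$0$, localization on the smooth stack $U$ gives an identity
\[
[U]=\sum_\Gamma\frac1{|\operatorname{Aut}\Gamma|}\,\nu_{\Gamma*}\frac{[F_\Gamma]}{e(N_\Gamma)}
\]
in the rational equivariant Chow group with $\lambda$ inverted. Each $F_\Gamma$ is a fibre product of stacks of stable maps to the $\PP(V_j)$ and of $\mu_d$-gerbes over $\PP(V_0)\times\PP(V_1)$, one for each edge of degree~$d$. The gluing map is $\nu_\Gamma$, and $N_\Gamma$ is the moving part of the deformation complex. All these objects are defined over~$\ZZ$, and $F_\Gamma$ is flat over~$\ZZ$. So the identity specializes to every characteristic.

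Now apply the virtual pullback to the closed substack $\Mb_{0,k}(W)\cap U$ of~$U$. It is defined by the vector bundle $p_*\varphi^*\cN_{W/P}$, and it commutes with $\nu_{\Gamma*}$. The preimage of this substack in $F_\Gamma$ is the analogous fibre product for~$W$. The fixed part of the bundle gives its virtual class. The Euler class of the moving part replaces $T_P$ by $T_W$ in $e(N_\Gamma)$. Restricting to the class $\beta$ gives the formula.
\end{proof}

\subsection{A recursion}

Fix a positive $\beta\in L_i$ and a collection $a$ with $w(a)=\kappa(\beta)$. A \emph{universal sum} is an expression
\begin{equation}\label{universal}
\sum c\,\gw{a_1}_{\beta_1}\cdots\gw{a_t}_{\beta_t},\qquad \beta=\beta_1+\dots+\beta_t+d\gamma_i+jf,
\end{equation}
in the invariants of~$Y'$, subject to the following conditions.
\begin{itemize}
\item The sum is over $t\ge0$, $d\ge0$, $j\ge-1$, positive classes $\beta_u$, and collections $a_u$ with $w(a_u)=\kappa(\beta_u)$. If $g_i>0$, then $d=0$.
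\item The coefficient $c$ is a rational function of $\gamma,\beta_1,\dots,\beta_t$. Its denominator is a product of factors $D_{i-1}\cdot\pi_*\beta$ and $D_i\cdot\sum_{u\in I}\beta_u$ with $I\ne\varnothing$.
\item This function depends only on the shape, on $a$, $d$, $j$, the $a_u$ and the numbers $E\cdot\beta_u$, and on the set of $u$ with $\pi_*\beta_u=0$.
\end{itemize}
We call the sum \emph{decomposable} if in each term either $d>0$ or at least two of the $\pi_*\beta_u$ are nonzero.

\begin{proposition}\label{recursion}
Put $m=E\cdot\beta$.
\begin{enumerate}
\item[(i)] If $\pi_*\beta=0$, then $\gw a_\beta=0$, except that $\gw f_f=-1$.
\item[(ii)] If $\pi_*\beta\ne0$ and $m\le0$, then $\gw a_\beta-\varepsilon\gw a^Y_{\pi_*\beta}$ is a decomposable universal sum. Here $\varepsilon=1$ if $m=0$ and $f\notin a$, and $\varepsilon=0$ otherwise.
\item[(iii)] If $\pi_*\beta\ne0$ and $m>0$, then $\gw a_\beta$ is a universal sum of terms $c\,\gw{a'}_{\beta+f}$, plus a decomposable universal sum.
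\end{enumerate}
\end{proposition}

\begin{proof}
(i) The curve lies in one fibre of $E\to B$. So the invariant vanishes if $a$ contains a pullback from $Y$ or two copies of~$f$. What remains is $\gw f_f=E\cdot f=-1$.

(ii) Lift the insertions to equivariant classes on~$W$. Classes from $Y$ are lifted by pullback, and $f$ is lifted to the class of a fibre of $\bE\to B$. The virtual dimension of $\Mb_{0,k}(W,\beta)$ is $\kappa(\beta)-m+1+k$, and the insertions have total degree $\kappa(\beta)+k$. As $m\le0$, the equivariant integral is zero. We compute it by Lemma~\ref{loc}. Maps to $Y\times\infty$ contribute $-\lambda^{-1}\varepsilon\gw a^Y_{\pi_*\beta}$. The tree consisting of one vertex on $Y'$ contributes $\lambda^{m-1}\gw a_\beta$.

Consider any other tree having a vertex $v$ on $Y'$ with $\pi_*\beta_v=\pi_*\beta$. We claim that it contributes zero. Each branch at $v$ lies over a single point of~$B$, and $\kappa(\beta_v)<\kappa(\beta)$. A branch gives zero if it carries a pullback from $Y$ or two lifts of~$f$. Otherwise it inserts at $v$ classes supported on~$E$, multiplied by powers of~$\psi$. These classes have codimension at least~$1$, and at least $2$ if the branch carries a lift of~$f$. So if $v$ has $k'$ special points, the insertions at $v$ have total degree at least $\kappa(\beta)+k'$. This exceeds the virtual dimension at~$v$, which proves the claim.

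For each remaining tree we have $\beta=\sum\beta_v+d\gamma_i+jf$. Here $v$ runs over the vertices on~$Y'$, the number $d$ is the total degree of the vertices on~$B$, and $j$ is the total degree of the edges. Either $d>0$, which forces $g_i=0$, or two of the $\pi_*\beta_v$ are nonzero. The edge factors are universal expressions in $\lambda$, $c_1(\cN)$ and $E|_E$. Apart from $\psi$-classes and evaluation classes, the vertex factors are inverse equivariant Euler classes of two complexes. On $Y'$ the complex is $Rp_*\varphi^*\cO(-E)$, of rank $1-E\cdot\beta_v$. On $B$ it is $Rp_*\varphi^*(\cN\oplus\cO)$, of rank $3+d_v(\kappa(\gamma_i)-2)$, where $d_v$ is the degree of the vertex. These ranks depend only on the discrete data allowed in~\eqref{universal}; this is why the shape includes $\kappa(\gamma_i)$ for rational centres. We expand in powers of~$\lambda$ and apply Lemma~\ref{reduction} at each vertex. The result is a decomposable universal sum.

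(iii) Put $D=\pi^*D_{i-1}$ and $h=D\cdot\beta\ne0$. If $f\in a$, write $a=(f,a^\circ)$ and put $z=f$. Otherwise put $a^\circ=a$ and $z=E$. Consider the WDVV equation in the class $\beta+f$:
\[
\sum\gw{E,z,a_1,e}_{\beta_1}\gw{e^\vee,D,D,a_2}_{\beta_2}
=\sum\gw{E,D,a_1,e}_{\beta_1}\gw{e^\vee,z,D,a_2}_{\beta_2}.
\]
The sums are over $\beta_1+\beta_2=\beta+f$, over partitions $a^\circ=a_1\sqcup a_2$, and over dual bases $e,e^\vee$. Terms with $\beta_1=0$ or $\beta_2=0$ give invariants of class $\beta+f$. Terms with both $\pi_*\beta_u\ne0$ are decomposable. In every other term one class is a positive multiple of~$f$, and that factor vanishes if it contains~$D$. By~(i), only the terms on the left with $\beta_1=f$ and $a_1=\varnothing$ survive. Their sum is $h^2\gw a_\beta$ if $z=f$, and $mh^2\gw a_\beta$ if $z=E$. We solve for $\gw a_\beta$.
\end{proof}

\subsection{Continuous pieces}

We refine the recursion by recording how many times each rational centre is covered. Let $\Lambda_i$ be the set of pairs $x=(d,b)\in\NN^i\times L_i$ such that $b_0\in\NN^r$, such that $d_l=0$ whenever $g_l>0$, and such that
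\[
\kappa_j(x):=\deg b+\sum_{l=1}^j\bigl(b_l+d_l\kappa(\gamma_l)\bigr)\ge0\qquad(1\le j\le i).
\]
This set depends only on the shape. The coordinates $b_0$, $\kappa_j$ and $d_l$ (for $g_l=0$) identify it with a free commutative monoid of finite rank. Put
\[
\cl_\gamma(x)=b+\sum d_l\gamma_l\in L_i.
\]

\begin{lemma}\label{finite}
For a positive point $\gamma$, the map $\cl_\gamma$ has finite fibres and sends nonzero elements to positive classes.
\end{lemma}

\begin{proof}
Define the level of a positive class as the index of its first nonzero component. The level of $\gamma_l$ is less than~$l$. The component of $\cl_\gamma(x)$ in $L_0$ bounds $b_0$ and those $d_l$ for which $\gamma_l$ has level~$0$.

Suppose that $b_0,\dots,b_{j-1}$ and the $d_l$ of level less than $j$ are bounded. These include $d_1,\dots,d_j$, so $\kappa_j\ge0$ bounds $b_j$ from below. Up to bounded terms, the coefficient of $f_j$ in $\cl_\gamma(x)$ is $b_j$ plus a positive combination of the $d_l$ of level~$j$. Hence these numbers are bounded too. If all the earlier numbers vanish, then $b_j\ge0$, and the coefficient is positive unless $b_j$ and the $d_l$ of level $j$ vanish as well. This proves both assertions.
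\end{proof}

\begin{proposition}\label{pieces}
For $x\in\Lambda_i$ and $w(a)=\kappa_i(x)$ there are rational functions $\Phi_{x,a}$ on~$\mathbb A$, regular at every positive point, with the following property. For every tower of the given shape, in any characteristic,
\begin{equation}\label{expansion}
\gw a_\beta=\sum_{\cl_\gamma(x)=\beta}\Phi_{x,a}(\gamma)\qquad(\beta\ne0,\ \kappa(\beta)=w(a)).
\end{equation}
\end{proposition}

\begin{proof}
We use induction on~$i$. For $i=0$ take the invariants of the base. For $x\in\Lambda_i$ let $\bar x=(y,d_i)\in\Lambda_{i-1}\times\NN$ be obtained by forgetting~$b_i$, and let $|\bar x|$ be its length in this free monoid. If $\gamma$ is positive and $\beta=\cl_\gamma(x)$, then $E\cdot\beta=-b_i$ and $\kappa(\beta)=\kappa_i(x)$. Moreover, $\pi_*\beta=0$ if and only if $\bar x=0$, by Lemma~\ref{finite}. So the discrete data in Proposition~\ref{recursion} do not depend on~$\gamma$.

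Define $\Phi_{x,a}$ for $x\ne0$ by the formulas of that proposition, read as follows. In~\eqref{universal}, sum over decompositions $x=\sum x_u+d\mathbf e+jf$ with $x_u\in\Lambda_i\setminus\{0\}$, where $\mathbf e$ is the unit vector for the coordinate~$d_i$. Replace $\gw{a_u}_{\beta_u}$ by $\Phi_{x_u,a_u}$, and evaluate $c$ at $\beta_u=\cl_\gamma(x_u)$. Replace $\gw a^Y_{\pi_*\beta}$ by $\Phi_{y,a}$ if $d_i=0$, and by $0$ otherwise.

Each sum is finite, because $d\le d_i$, the $\bar x_u$ are bounded by~$\bar x$, and $j+\sum\kappa_i(x_u)$ is fixed by $x$ and~$d$. The recursion terminates by induction on $|\bar x|$ and then on $\max(-b_i,0)$. By Lemma~\ref{finite}, no denominator vanishes at a positive point.

Now fix a tower. Summing over a fibre of $\cl_\gamma$ shows that the right sides of~\eqref{expansion} satisfy the relations of Proposition~\ref{recursion}. The left sides satisfy them too, and we claim that they vanish outside $\cl_\gamma(\Lambda_i)$. Indeed, if $\gw a_\beta\ne0$, then $\kappa(\beta)\ge0$ and some term of its relation is nonzero. The claim follows by induction on the degree of $\pi_*\beta$ with respect to an ample divisor, and then on $\max(m,0)$. On $\cl_\gamma(\Lambda_i)$ the relations have only one solution, by induction on $\max\{|\bar x|:\cl_\gamma(x)=\beta\}$ and then on $\max(m,0)$. This proves~\eqref{expansion}.
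\end{proof}

\section{Real threefolds}\label{sec:real}

In this section we construct many towers whose two-point invariants are even.

\subsection{Parity}

Real Fano threefolds with disconnected real locus are studied systematically in~\cite{FM}. We need only the following examples.

\begin{lemma}\label{realbase}
There is a base $X_\RR$ over $\RR$ whose real locus is disconnected.
\end{lemma}

\begin{proof}
In $\Res_{\CC/\RR}\PP^3$ consider the three real equations
\[
|z_1|^2+|z_2|^2=|z_0|^2+|z_3|^2,\qquad z_0\bar z_3=0.
\]
Their real solutions form two disjoint spheres. In $\Res_{\CC/\RR}(\PP^1\times\PP^1)$ consider
\[
2(|z_0|^2-|z_1|^2)(|w_0|^2-|w_1|^2)=(|z_0|^2+|z_1|^2)(|w_0|^2+|w_1|^2).
\]
Its real solutions are separated by the sign of $|z_0|^2-|z_1|^2$. In both cases the real locus is cut out transversally, so a small general perturbation is as required.
\end{proof}

\begin{proposition}\label{parity}
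Let $Y$ be a smooth projective real threefold with disconnected real locus. Let $\Pi\subset\Pic Y$ be a subgroup containing $K_Y$ and an ample class, and let $\beta\in\Hom(\Pi,\ZZ)$ satisfy $\kappa(\beta)=4$. Then the sum of the invariants $\gw{\pt,\pt}$ over all homology classes inducing $\beta$ is an even integer.
\end{proposition}

\begin{proof}
We may compute the invariants symplectically~\cite{Si}. Let $\sigma$ be complex conjugation on $M=Y(\CC)$. Choose an anti-invariant K\"ahler form in the ample class, a generic tame almost complex structure $J$ for which $\sigma$ is anti-holomorphic, and points $x,y$ in different components of $Y(\RR)$.

Call a simple $J$-sphere \emph{real} if its image is $\sigma$-invariant. Then $\sigma$ induces an involution of its domain. Consider collections of simple spheres, no two equal or conjugate, with marked points, no two of which on one sphere are equal or conjugate. Their moduli spaces are regular. Their evaluation maps are transversal to any given incidence conditions, where a marked point fixed by the involution takes values in $Y(\RR)$ and any other takes values in~$M$. This is the transversality theorem of \cite[Chapters~3 and~6]{MS} in its real form, cf.~\cite{We}: one perturbs $J$ near an injective point with non-real image and extends the perturbation by symmetry.

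We record the resulting real dimensions. A non-real sphere $C$ moves in dimension $2\kappa(C)$ and a real one in dimension $\kappa(C)$. In particular $\kappa(C)\ge0$. Passing through $x$ or $y$ imposes $2$ conditions at a fixed point of the domain, and $4$ conditions elsewhere. The meeting of two spheres imposes at least one condition.

Take a stable map of class $\beta$ through $x$ and~$y$. Among its underlying simple spheres and their conjugates, choose a shortest chain $C_1,\dots,C_t$ joining $x$ to~$y$. Since $y$ is real, any tail of the chain may be replaced by its conjugate. By minimality, no two $C_u$ are equal or conjugate, and the same holds for the two special points on each~$C_u$. Hence $\sum\kappa(C_u)\le4$, and transversality applies to the chain.

Suppose $t\ge2$. Spheres through $x$ exist only for $\kappa\ge2$, so they move in dimension at most $2\kappa-4$, whether real or not. The same is true for~$y$. The chain therefore moves in dimension at most $8-4-4-(t-1)<0$, which is impossible. So $t=1$.

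If $C_1$ is real, it cannot pass through both $x$ and $y$ at fixed points, because the fixed locus of its involution is connected or empty. It would then move in dimension at most $4-2-4<0$. So $C_1$ is non-real, has $\kappa=4$, and is isolated and regular. Any other nonconstant component has $\kappa=0$. By the dimension count it can neither pass through $x$ or $y$ nor meet $C_1$ elsewhere. Hence the stable map is $C_1$ itself.

The moduli space is thus regular and, by Gromov compactness, finite. Each of its points contributes~$\pm1$, and $\sigma$ acts freely on it.
\end{proof}

Put $F_1=F=\RR((t))$, and $F_s=\CC((t^{2/s}))$ for $s=2,4,8,\dots$. These fields form a chain of Galois extensions of~$F$, with $[F_s:F]=s$.

\begin{corollary}\label{even}
For every tower over $X_\RR\otimes F$ and every $\beta$ with $\kappa(\beta)=4$, the invariant $\gw{\pt,\pt}_\beta$ is an even integer.
\end{corollary}

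\begin{proof}
The tower spreads out over a smooth finitely generated $\RR$-subalgebra of~$F$. As $F$ is formally real, this algebra has a real point by the Artin--Lang theorem. The fibre at this point has the same invariants, and its real locus surjects onto $X_\RR(\RR)$. Proposition~\ref{parity} applies.
\end{proof}

\subsection{Approximation of centres}

Assume that all $s_i$ are powers of~$2$, and put $s_0=2$. For a power $s$ of $2$ define
\[
L_i^{(s)}=\{b\in L_i: b_j\text{ is divisible by }\max(s_j/s,1)\text{ for }0\le j\le i\}.
\]
Fix $o\in X_\RR(\RR)$. An $F_s$-point of a tower over $X_\RR\otimes F$ is \emph{accessible} if its image is joined to $o$ by a chain of rational curves over~$F_s$. Points and rational curves lift through blowups, and the nontrivial fibres are lines. So any two accessible points are joined by such a chain in the tower itself. For $s\ge2$ every point is accessible: by \cite[Theorem~2]{Ko}, R-equivalence classes on a smooth proper rationally connected family specialize bijectively, and the residue field of $F_s$ is~$\CC$.

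Call a tower \emph{good} if each $B_j$ is a geometrically connected curve over $F_{s_j}$ with an accessible $F_{s_j}$-point. On a good tower, a curve defined over $F_s$ has its class in $L_i^{(s)}$. Indeed, the Galois group of $F_s$ permutes the components of $E_j$ in orbits of length $\max(s_j/s,1)$, and similarly for the hyperplane classes.

We shall often use that a smooth irreducible variety with a rational point over a finite extension of $F$ has Zariski dense rational points.

\begin{lemma}\label{curves}
Let $Y=Y_i$ be the top of a good tower. Let $b\in L_i^{(s)}$ and $g,N\ge0$. Let $Z$ be a finite set of accessible $F_s$-points that has $s|Z|$ distinct conjugates, and let $\Delta\subset Y$ be a smooth curve or empty. Then there is a smooth geometrically connected curve $C\subset Y_{F_s}$ of genus~$g$, with an $F_s$-point, such that:
\begin{enumerate}
\item[(a)] its class is congruent to $b$ modulo~$2^N$, and $\deg C$ and $\kappa(C)$ exceed any given bound;
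\item[(b)] $C$ contains $Z$ and is disjoint from its other conjugates;
\item[(c)] $C$ meets $\Delta$ only at points of~$Z$, and is not tangent to it.
\end{enumerate}
\end{lemma}

\begin{proof}
For $1\le j\le i$ take the fibre of $E_j$ over an accessible point of~$B_j$. For $j=0$ take complex lines representing the basis of~$L_0$. Lift these curves to maps $T\colon\PP^1\to Y$ over~$F_{s'}$, where $s'=\max(s,s_j)$. The classes $(s'/s)[T]$ lie in $L_i^{(s)}$. Their leading terms form the standard basis of this lattice, so they generate it.

Map a smooth pointed $F_s$-curve $C_0$ of genus $g$ to an accessible $F$-point of~$Y$. Join this point to $T$ by a chain $S$ over~$F_{s'}$. Attach $S\cup T$ at one closed point of $C_0$ with residue field~$F_{s'}$, and attach $S$ at $2^N-1$ other such points. This adds $(s'/s)[T]$ to the class modulo~$2^N$. Repeat until the class is congruent to~$b$. For each $z\in Z$ attach $2^N$ copies of a chain ending at~$z$, and mark the end of one copy. We obtain a nodal curve of arithmetic genus $g$ over~$F_s$, with a map to~$Y$. Lift the map to an embedding in $Y\times\PP^M$.

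We use the following result of \cite{GHS}, proved over non-closed fields in \cite[\S1]{Ko}. Given a line bundle on such a curve, one can attach a Galois-invariant set of free rational curves at general points so that the normal bundle of the union is globally generated and its twist by the line bundle has no~$H^1$. This remains true when more such teeth are attached. By density of rational points we may replace each Galois orbit of teeth by $2^N$ orbits from the same family. The class modulo $2^N$ is then unchanged. Further groups of $2^N$ teeth make $\deg$ and $\kappa$ as large as we wish.

Take the line bundle sufficiently negative. Then the space of deformations through the marked points is smooth at our curve. Its general member is smooth of genus~$g$, and its normal bundle $\cN$ satisfies $H^1(\cN(-2Z-p_1-p_2))=0$ for all points $p_1,p_2$. Since $\dim Y=3$, the general member projects isomorphically to a curve in~$Y$. That curve has general tangent directions at~$Z$, and outside $Z$ it avoids any given subset of codimension~$2$. Hence (b) and (c) hold on a dense open subset of the Weil restriction to $F$ of this family. Adding one moving marked point and using density of rational points once more, we obtain~$C$.
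\end{proof}

Call a shape \emph{prepared} if all $s_i$ are powers of~$2$, and if $g_i=0$ implies that $i\ge2$, $g_{i-1}>0$ and $s_{i-1}=s_i$. Call a positive point $\gamma\in\mathbb A$ \emph{admissible} if $\gamma_i\in L_{i-1}^{(s_i)}$ for all~$i$.

\begin{proposition}\label{approx}
Let $\gamma$ be admissible for a prepared shape and let $N\ge0$. There is a tower of this shape over $X_\RR\otimes F$ whose classes $\gamma'$ are admissible and congruent to $\gamma$ modulo~$2^N$. The numbers $\deg\gamma'_i$ with $g_i=0$ can be made arbitrarily large, each one after the earlier ones have been fixed.
\end{proposition}

\begin{proof}
We build a good tower with Lemma~\ref{curves}. Whenever $s=1$ we take $Z\ne\varnothing$, so that every centre has an accessible point. A centre of positive genus that is not immediately followed by a rational centre is supplied directly by the lemma.

If $g_i=0$, we construct $B_{i-1}$ and $B_i$ together. Write $\gamma_i=b-\nu f_{i-1}$ with $b\in L_{i-2}^{(s_i)}$. Choose a rational curve $C\subset Y_{i-2}$ over $F_{s_i}$ whose class is congruent to~$b$, with $\deg C$ large and with
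\[
\nu':=\kappa(C)-\kappa(\gamma_i)>0.
\]
Then $\nu'\equiv\nu\pmod{2^N}$. Apply the lemma again, with genus $g_{i-1}$ and class $\gamma_{i-1}$. Take for $Z$ a set of $\nu'$ rational points of~$C$, and for $\Delta$ the union of the conjugates of~$C$. This gives~$B_{i-1}$. Let $B_i$ be the strict transform of~$\Delta$. The class of its components is $\gamma_i'=[C]-\nu'f_{i-1}$. It is congruent to~$\gamma_i$, and $\kappa(\gamma_i')=\kappa(\gamma_i)$.
\end{proof}

\section{Non-rationality of types \type{3,3} and \type{1,1,1,1}}\label{sec:end}

In this section we transfer the parity statement to positive characteristic and prove Theorem~\ref{criterion}.

\begin{proposition}\label{transfer}
Fix a prepared shape. For every admissible $\gamma$ and every $x\in\Lambda_n$ with $\kappa_n(x)=4$, we have $\Phi_{x,(\pt,\pt)}(\gamma)\in2\ZZ_2$.
\end{proposition}

\begin{proof}
Write $\Phi_x$ for $\Phi_{x,(\pt,\pt)}$ and let $x=(d,b)$. Order $\NN^n$ lexicographically, with the last coordinate most significant. This is a well-ordering. We use induction on~$d$, for all $b$ and $\gamma$ at once.

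Given~$N$, choose a tower as in Proposition~\ref{approx} such that
\[
\deg\gamma_i'>\deg b+\sum_{l<i}d_l\deg\gamma_l'\qquad\text{whenever }g_i=0.
\]
Put $\beta=\cl_{\gamma'}(x)$. Suppose that $x'=(d',b')\in\Lambda_n$ has the same image. As $\deg b'\ge0$, we have
\[
\sum d_i'\deg\gamma_i'\le\deg b+\sum d_i\deg\gamma_i'.
\]
By the choice of degrees this forces $d'\le d$, and $d'=d$ forces $x'=x$. So by induction all terms in the expansion~\eqref{expansion} of $\gw{\pt,\pt}_\beta$, other than $\Phi_x(\gamma')$, lie in~$2\ZZ_2$. The total is even by Corollary~\ref{even}. Hence $\Phi_x(\gamma')\in2\ZZ_2$.

As $N\to\infty$, the points $\gamma'$ tend to $\gamma$ in $\mathbb A(\QQ_2)$. Since $\Phi_x$ is regular at~$\gamma$, it follows that $\Phi_x(\gamma)\in2\ZZ_2$.
\end{proof}

\begin{lemma}\label{tower}
Let $X$ be a $\kk$-rational base over a perfect field $\kk$ with absolute Galois group~$\ZZ_2$. Then there is a tower over $X$ of prepared shape, with admissible classes, whose top has a birational morphism to~$\PP^3$.
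\end{lemma}

\begin{proof}
By \cite[\S4]{CP}, any nonzero ideal on a smooth projective threefold becomes invertible after finitely many blowups with regular integral centres. Apply this to the base ideal of a birational map $X\dashrightarrow\PP^3$. The centres are closed points and smooth curves.

At any stage we may insert the blowup of a smooth curve that is disjoint from the images of all later centres. The later centres lift isomorphically, and the new top maps to the old one. The field $\kk$ is infinite, so general complete intersections are available over its finite extensions.

Suppose a centre is a closed point $z\in Y$. Over $\kk(z)$ take a general complete intersection curve of high degree through one point above~$z$, and let $C$ be the disjoint union of its conjugates. The strict transform of $C$ in $\Bl_zY$ misses the images of the later centres, so we may blow it up. The result is also obtained from $Y$ by blowing up $C$ and then the fibre over~$z$. In this way all centres become curves.

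Next, before each rational centre with $s$ geometric components, insert the union of the conjugates of a general complete intersection curve of positive genus over the extension of degree~$s$. The shape is now prepared.

A component of $B_i$ is fixed by the subgroup $s_i\ZZ_2$ of the Galois group. This subgroup permutes the components of $E_j$ in orbits of length $\max(s_j/s_i,1)$, and the hyperplane classes in orbits of length $\max(2/s_i,1)$. So the classes are admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{criterion}}]
Suppose that $X(\kk)\ne\varnothing$ and that $H_1$ is Galois-invariant. Forgetting the first factor is then a birational morphism onto $\PP^3$, or onto the Weil restriction of $\PP^1$ from a cubic \'etale algebra. So $X$ is $\kk$-rational.

Conversely, suppose that $X$ is $\kk$-rational. Then it has a $\kk$-point. Assume that no $H_i$ is invariant. A subgroup of $\mathfrak S_2$ or $\mathfrak S_4$ with no common fixed point contains an element with no fixed point. Spread out~$X$, the birational map, and a Galois extension over which $X$ is a complete intersection, over a normal finitely generated subring of~$\kk$. By the Chebotarev density theorem there is a closed point at which the fibre is smooth and rational and the Frobenius fixes no~$H_i$.

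If this Frobenius acts as a $4$-cycle, pass to the quadratic extension of the residue field. Then pass to the union of all extensions of odd degree. The resulting field has Galois group $\ZZ_2$ and trivial Brauer group, and the fibre is a rational base over it. Let $\theta\colon Y_n\to\PP^3$ be given by Lemma~\ref{tower}.

A general line $\ell\subset\PP^3$ lies in the open set over which $\theta$ is an isomorphism. Let $\beta\in L_n$ be the class of $\theta^{-1}(\ell)$, so that $\kappa(\beta)=4$. A stable map of class $\beta$ has degree $1$ with respect to $\theta^*\cO(1)$. If it passes through two distinct points of $\theta^{-1}(\ell)$, its image in $\PP^3$ is~$\ell$, so it is an isomorphism onto $\theta^{-1}(\ell)$. The normal bundle of this curve is $\cO(1)^{\oplus2}$. Hence
\[
\gw{\pt,\pt}_\beta=1.
\]
By Propositions~\ref{pieces} and~\ref{transfer} the same number lies in~$2\ZZ_2$. This contradiction proves the theorem.
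\end{proof}

If $\rho(X)=1$, no $H_i$ is invariant. So Theorem~\ref{criterion} gives Theorem~\ref{main}(iii), and the proof of Theorem~\ref{main} is complete.

\end{document}
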